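# Cross-Balanced Perturbation in Solving Extensive-Form Games in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

This paper shows that an $\varepsilon$-Nash equilibrium of any two-player zero-sum extensive-form game with perfect recall can be computed in expected time $\tilde O(N+\sqrt{Nd}/\varepsilon)$. Here $N$ is the size of the game tree and $d\le N+1$ is the number of sequences. The bound is at most $\tilde O(N/\varepsilon)$ and does not depend on the depth or on any condition number. Earlier general guarantees with a $1/\varepsilon$ rate carry an extra factor that is polynomial in the size of the game. First, we construct a dilated perturbation whose weights for each player depend on a balanced strategy of the opponent. Second, we give a sampling algorithm whose last iterate converges linearly to the perturbed equilibrium. Third, we implement each sampled update in polylogarithmic time on trees of arbitrary depth. Finally, we derive a faster algorithm for box-constrained $\ell_\infty$ regression.

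## 1 Introduction

This paper develops a payoff perturbation that solves zero-sum extensive-form games in nearly linear time. These games model sequential decisions under imperfect information. In the sequence form they are bilinear saddle-point problems (von Stengel, 1996), and large instances are solved by first-order methods of two kinds.

Methods of the first kind traverse the whole tree in each iteration. With dilated regularizers they converge at the rate $1/\varepsilon$ (Hoda et al., 2010; Kroer et al., 2020). The sharpest general analysis gives about $\Lambda/\varepsilon$ traversals, where $\Lambda$ is the logarithm of the number of reduced pure strategies (Fan et al., 2024). This factor is polynomial in the tree size $N$. On a complete binary tree with alternating public moves, $\Lambda=\Theta(\sqrt N)$.

Methods of the second kind sample plays (Lanctot et al., 2009). The best of them need $\tilde O(\mathrm{poly}(H)\,d/\varepsilon^2)$ plays, where $H$ is the depth and $d$ is the number of sequences (Bai et al., 2022; Fiegel et al., 2023). They scale linearly with the game, but quadratically with $1/\varepsilon$.

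Payoff perturbation makes the strategies themselves converge, without averaging (Liu et al., 2023; Sokota et al., 2023). Abe et al. (2026) obtain a linear rate by perturbing only one player. Their constants depend on the game and can be arbitrarily bad, and their proof does not cover the dilated regularizers that make updates on trees cheap. Thus a basic question about cost remains: can one method have both the $1/\varepsilon$ rate and a nearly linear dependence on the game?

We show that it can. For every game with payoffs in $[-1,1]$, our algorithm returns a profile with NashConv at most $\varepsilon$ in expected time
$$
\tilde O\Big(N+\frac{\sqrt{Nd}}{\varepsilon}\Big)
$$
(Theorem 4.3). The output is the last iterate. The bound is at most $\tilde O(\min\{N/\varepsilon,\;N+d/\varepsilon^2\})$. For a dense $m\times n$ matrix game it equals the variance-reduction bound $\tilde O(mn+\sqrt{mn(m+n)}/\varepsilon)$ of Carmon et al. (2019). To our knowledge, even $\tilde O(N/\varepsilon)$ was not known for general extensive-form games.

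The main idea is to choose the two players' perturbations together. Sampling errors in one player's update arise from the movement of the other player. We weight each perturbation so that it penalizes exactly this movement, while its range stays logarithmic (Theorem 3.1).

## 2 Preliminaries

**Extensive-form games.** We consider a finite game tree with $N$ nodes, chance moves, and two players $x$ and $y$ with perfect recall. At a leaf $\omega$, player $x$ pays $u_\omega\in[-1,1]$ to player $y$. Let $c_\omega>0$ be the product of the chance probabilities on the path to $\omega$. We assume that every node has at most two children. Splitting larger moves into binary ones preserves the game and changes its size by a constant factor.

**Sequence form.** Let $\Sigma_x$ be the set of action sequences of player $x$, including the empty sequence $\varnothing$. For an information set $I$, let $p(I)$ be the sequence leading to it. We write $a\in I$ for the sequences ending with an action at $I$, and $i'\succeq i$ if $i$ is a prefix of $i'$. The strategy space is
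$$
\mathcal X=\Big\{x\in\mathbb R_{\ge0}^{\Sigma_x}:\ x_\varnothing=1,\ \sum_{a\in I}x_a=x_{p(I)}\text{ for all }I\Big\},
$$
and $x(a|I)=x_a/x_{p(I)}$. Define $\Sigma_y$ and $\mathcal Y$ in the same way, and put $d=|\Sigma_x|+|\Sigma_y|\le N+1$.

A leaf $\omega$ determines sequences $i(\omega)\in\Sigma_x$ and $j(\omega)\in\Sigma_y$. We abbreviate $x_\omega=x_{i(\omega)}$ and $y_\omega=y_{j(\omega)}$. For every profile $z=(x,y)$,
$$
x^\top Ay=\sum_\omega c_\omega u_\omega x_\omega y_\omega,\qquad \sum_\omega c_\omega x_\omega y_\omega=1. \tag{1}
$$
The first equation defines $A$. The second holds because its terms are the probabilities of the leaves.

**Nash equilibrium.** We measure accuracy by
$$
\mathrm{NashConv}(z)=\max_{y'\in\mathcal Y}x^\top Ay'-\min_{x'\in\mathcal X}x'^\top Ay .
$$
The gradient operator $F(z)=(Ay,-A^\top x)$ satisfies $\langle F(z)-F(z'),z-z'\rangle=0$.

**Additional notation.** The symbol $\tilde O$ hides fixed powers of $\log(N/\varepsilon)$. Time counts real arithmetic operations, comparisons, evaluations of $\exp$ and $\ln$, and uniform random draws. Every definition and statement for player $x$ has a counterpart for player $y$.

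## 3 Cross-Balanced Payoff Perturbation

### 3.1 Construction

Let $n_i=|\{i':i'\succeq i\}|$ and $n_I=\sum_{a\in I}n_a$. The *balanced strategy* $\bar x$ is given by $\bar x(a|I)=n_a/n_I$. We assign to each sequence the weight
$$
\gamma_i=\frac1{d\,\bar x_i}+\sum_{\omega:\,i(\omega)=i}c_\omega\bar y_\omega . \tag{2}
$$
The first term depends on the player's own tree. The second is the counterfactual reach probability under the *opponent's* balanced strategy.

Working upward in the tree, define
$$
\Gamma_i=\gamma_i+\sum_{I:\,p(I)=i}\Gamma_I,\qquad \Gamma_I=\max_{a\in I}\Gamma_a .
$$
Let the *temperature* $\tau_I$ be $\Gamma_I$ rounded up to an integer power of two. The rounding serves only to speed up the implementation. Our perturbation is the dilated divergence
$$
D(x,x')=\sum_I\tau_I\sum_{a\in I}x_a\ln\frac{x(a|I)}{x'(a|I)},
$$
where $x'$ is strictly positive and terms with $x_a=0$ vanish. For profiles, $D(z,z')=D(x,x')+D(y,y')$.

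Given a score vector $\theta\in\mathbb R^{\Sigma_x}$, set
$$
Q_i=\theta_i+\sum_{I:\,p(I)=i}V_I,\qquad V_I=\tau_I\ln\sum_{a\in I}\bar x(a|I)\,e^{Q_a/\tau_I},\qquad \Psi(\theta)=Q_\varnothing . \tag{3}
$$
The *response* $x(\theta)$ plays $a$ at $I$ with probability $\bar x(a|I)e^{(Q_a-V_I)/\tau_I}$. It maximizes $\langle\theta,x\rangle-D(x,\bar x)$, and the maximum is $\Psi(\theta)$ (Lemma A.2). When $\theta$ contains scores for both players, $z(\theta)$ denotes the pair of responses.

For a strength $\mu>0$, the perturbed game is
$$
\min_{x\in\mathcal X}\max_{y\in\mathcal Y}\ \big\{x^\top Ay+\mu D(x,\bar x)-\mu D(y,\bar y)\big\}.
$$
By Brouwer's theorem, it has an equilibrium $z^\mu=z(\theta^\mu)$ with $\theta^\mu=-F(z^\mu)/\mu$.

### 3.2 Properties of the Perturbation

**Theorem 3.1.** *Let $x,x'\in\mathcal X$ and $y,y'\in\mathcal Y$, with $x'$ and $y'$ strictly positive.*

*(a) Range:* $D(x,\bar x)\le4\ln d$.

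*(b) Movement:* $\sum_\omega c_\omega\bar y_\omega\big(\sqrt{x_\omega}-\sqrt{x'_\omega}\big)^2\le D(x,x')$.

*(c) Stability: for every $\theta$, every sequence $i$, and $|s|\le1/(d\bar x_i)$,*
$$
\Psi(\theta+se_i)\le\Psi(\theta)+s\,x_i(\theta)+d\,\bar x_i\,x_i(\theta)\,s^2 .
$$

*(d) Coupling:*
$$
|x^\top A(y-y')|\le2\sqrt{d\,D(y,y')},\qquad |(x-x')^\top A(y-y')|\le4\sqrt{d\,D(x,x')\,D(y,y')}.
$$

Parts (b) and (c) are designed to match. By (c), noise in the scores of player $x$ is charged with the weights $\bar x_i$. By (b) applied to player $y$, the divergence of $y$ controls its movement with those same weights.

**Corollary 3.2.** *Every strictly positive profile $z$ satisfies*
$$
\mathrm{NashConv}(z)\le8\mu\ln d+\sqrt{8d\,D(z^\mu,z)} .
$$

Both proofs are in Appendix A.

## 4 Balanced Perturbed Relaxation

This section presents our algorithm, Balanced Perturbed Relaxation (BPR). Given $\mu\in(0,1/2]$, set
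$$
\beta=\max\Big\{2\mu,\sqrt{\tfrac d{2N}}\Big\},\qquad \rho=\frac\mu\beta,\qquad S=\ln\frac{8d}{\mu^2},\qquad R=\frac{8d(1+S)}{\beta^2}. \tag{4}
$$
Then $\beta\le1$, $\rho\le1/2$, and $R\le16N(1+S)$.

Each leaf stores two numbers $\hat x_\omega,\hat y_\omega\in[0,1]$, which are delayed estimates of $x_\omega$ and $y_\omega$. These *tables* define an estimate $\hat F$ of the gradient:
$$
\hat F_{x,i}=\sum_{\omega:\,i(\omega)=i}c_\omega u_\omega\hat y_\omega,\qquad \hat F_{y,j}=-\sum_{\omega:\,j(\omega)=j}c_\omega u_\omega\hat x_\omega .
$$

BPR starts from $\theta^0=0$ and runs in epochs. Write $z^k=z(\theta^k)$. Epoch $k$ simulates the following Markov jump process for time $S$.

1. Initialize $\hat x_\omega=x^k_\omega$ and $\hat y_\omega=y^k_\omega$ at every leaf.
2. At all times, the current profile is $(x,y)=z(\theta)$, where
$$
\theta=(1-\rho)\theta^k-\hat F/\beta . \tag{5}
$$
3. The entry $\hat y_\omega$ is updated at rate $\lambda_\omega$, where
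$$
\lambda_\omega=1+R\,c_\omega(x_\omega+\bar x_\omega)(y_\omega+\hat y_\omega),\qquad \hat y_\omega\leftarrow\hat y_\omega+\frac{y_\omega-\hat y_\omega}{\lambda_\omega}. \tag{6}
$$
The entry $\hat x_\omega$ follows the same rule with the players exchanged.
4. At time $S$, set $\theta^{k+1}=\theta$.

To simulate step 3, draw an exponential waiting time with the total rate, and choose one entry with probability proportional to its rate. Each update changes one coordinate of $\theta$.

### 4.1 Last-Iterate Convergence Rate

**Theorem 4.1.** *For every $\mu\in(0,1/2]$ and $k\ge0$,*
$$
\mathbb E\big[D(z^\mu,z^{k+1})\mid\theta^k\big]\le\Big(1-\frac\rho2\Big)D(z^\mu,z^k).
$$
*In particular, $\mathbb E\,D(z^\mu,z^k)\le8(1-\rho/2)^k\ln d$.*

Thus the divergence shrinks by a constant factor every $O(1+\sqrt{d/N}/\mu)$ epochs.

### 4.2 Running Time

Up to logarithms, an epoch costs as much as one traversal of the tree.

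**Theorem 4.2.** *From any $\theta^k$, an epoch can be simulated exactly in expected time $O(NS^2\log^5N)$.*

Our main result follows.

**Theorem 4.3.** *Let $\varepsilon\in(0,1]$. Run BPR with $\mu=\varepsilon/(16\ln d)$, and return the first $z^k$ with $\mathrm{NashConv}(z^k)\le\varepsilon$. The expected running time is*
$$
\tilde O\Big(N+\frac{\sqrt{Nd}}\varepsilon\Big).
$$

Theorems 4.2 and 4.3 are proved in Appendix C. The parameters depend only on $N$, $d$, and $\varepsilon$.

### 4.3 Proof Sketch of Theorem 4.1

The complete proof is in Appendix B.

**(1) Mean motion.** Whatever its rate, each table entry drifts toward its target at unit speed. Skew-symmetry then removes the payoff matrix from the drift of $D(z^\mu,z)$. What remains is a contraction and a negative term $-(1-\rho)D(z,z^k)$.

**(2) Variance.** The factor $x_\omega$ in the rate (6) cancels the factor $x_i(\theta)$ in Theorem 3.1(c). The noise for player $x$ is therefore at most
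$$
\frac{2d}{\beta^2R}\sum_\omega c_\omega\bar x_\omega\big(\sqrt{y_\omega}-\sqrt{\hat y_\omega}\big)^2 .
$$
The weights in this sum are fixed, although the sampling distribution keeps changing.

**(3) Absorbing the variance.** By Theorem 3.1(b), this sum is controlled by present and past values of $D(y,y^k)$. The negative term from step (1) absorbs it.

## 5 Application to $\ell_\infty$ Regression

**Corollary 5.1.** *Let $B\in\mathbb R^{m\times n}$ and $b\in\mathbb R^m$ satisfy $\|B_r\|_1+|b_r|\le1$ for every row $r$, and put $M=\mathrm{nnz}(B)+m+n$. Then $\min_{v\in[-1,1]^n}\|Bv-b\|_\infty$ can be solved to additive error $\varepsilon$ in expected time $\tilde O\big(M+\sqrt{M(m+n)}/\varepsilon\big)$.*

*Proof.* Player $y$ chooses a row $r$ and a sign $\sigma$. Chance chooses column $l$ with probability $|B_{rl}|$. Player $x$ observes only $l$, chooses a sign $s_l$, and pays $\sigma s_l\,\mathrm{sign}(B_{rl})$. With the remaining probability $q_r=1-\|B_r\|_1$, if it is positive, the game instead ends with payment $-\sigma b_r/q_r$.

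For $v_l=\mathbb E s_l$, the expected payment is $\sigma(Bv-b)_r$. The game has $N=O(M)$ and $d=O(m+n)$, so Theorem 4.3 applies. ∎

This improves the $\tilde O(M/\varepsilon)$ bound of Sherman (2017) by a factor of up to $\sqrt{M/(m+n)}$.

## 6 Related Literature

Counterfactual regret minimization (Zinkevich et al., 2007) and methods with dilated regularizers are the standard solvers for extensive-form games. Fan et al. (2024) show that the unweighted dilated entropy is nearly optimal for a player facing arbitrary losses. Our weights use the structure of the actual game, so their lower bound does not apply. Variance-reduced sampling (Schmid et al., 2019) and block-coordinate updates (Chakrabarti et al., 2023) have also been studied, without a nearly linear $1/\varepsilon$ guarantee.

Balanced strategies and the associated dilated regularizers come from bandit learning (Bai et al., 2022; Fiegel et al., 2023). The first term of (2) is a version of their weights. Weights depending on the opponent's *current* strategy appear in Sherman (2017) and Perolat et al. (2021). The step specific to this paper is to use the opponent's fixed balanced strategy, which makes Theorem 3.1(b) and (c) match.

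Our epochs follow the scheme of Carmon et al. (2019, 2020), in which a proximal term pays for the variance of a sampled gradient. Local-norm analysis and sampling from the current iterates also appear there and in Sidford and Tian (2018). The tables are in the spirit of SAGA (Defazio et al., 2014; Balamurugan and Bach, 2016). The data structure adapts heavy-path decomposition (Sleator and Tarjan, 1983) and dynamic expression trees (Cohen and Tamassia, 1995).

For matrix games, Carmon et al. (2024) give faster algorithms in some rectangular regimes. Karmarkar et al. (2026) need only $\tilde O(\varepsilon^{-2/3})$ matrix-vector products, and leave running-time improvements open. Linear programming solves the sequence form in time $N+d^{\omega_0+o(1)}\log(1/\varepsilon)$, where $\omega_0$ is the matrix multiplication exponent (Jiang et al., 2026). That is preferable at very high accuracy.

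## 7 Conclusion and Limitations

Choosing the two players' perturbations together yields a last-iterate method that solves every zero-sum extensive-form game with perfect recall in expected time $\tilde O(N+\sqrt{Nd}/\varepsilon)$.

The algorithm is randomized and sequential, and it needs the explicit tree. It is a solver rather than an uncoupled learning rule. Its linear convergence is to the perturbed equilibrium, so it does not give the game-dependent $\log(1/\varepsilon)$ rate of Abe et al. (2026) or settle the convergence of their dilated Euclidean method. We count real operations, have not optimized logarithmic factors, and report no experiments.

## Appendix A. Proofs of Theorem 3.1 and Corollary 3.2

### A.1 Proof of Theorem 3.1

Let $\mathrm{kl}(p,q)=p\ln(p/q)-p+q$. Applying $\ln t\le t-1$ to $t=\sqrt{q/p}$ gives
$$
\mathrm{kl}(p,q)\ge(\sqrt p-\sqrt q)^2. \tag{7}
$$
We use two lemmas, which are proved below.

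**Lemma A.1.** *For all $x\in\mathcal X$, we have $x_i\le d\bar x_i$ and $\langle\gamma,x\rangle=1+|\Sigma_x|/d\le2$. For strictly positive $x'\in\mathcal X$,*
$$
\sum_i\gamma_i\,\mathrm{kl}(x_i,x_i')\le D(x,x')\le2\sum_i\gamma_i\,\mathrm{kl}(x_i,x_i'). \tag{8}
$$
*The temperatures lie in $[1/d,2]$ and do not increase down the tree.*

**Lemma A.2.** *For all $x\in\mathcal X$ and all $\theta$,*
$$
D(x,x(\theta))=\Psi(\theta)-\langle\theta,x\rangle+D(x,\bar x). \tag{9}
$$
*Hence $\Psi(\theta)=\max_x\{\langle\theta,x\rangle-D(x,\bar x)\}$ is convex, with gradient $x(\theta)$. Moreover,*
$$
\begin{aligned}
D(x(\theta),x(\theta+g))&=\Psi(\theta+g)-\Psi(\theta)-\langle g,x(\theta)\rangle\\
&=\max_{x\in\mathcal X}\big\{\langle g,x-x(\theta)\rangle-D(x,x(\theta))\big\},
\end{aligned}\tag{10}
$$
$$
\langle\theta'-\theta,\,x(\theta)-x\rangle=D(x,x(\theta'))-D(x,x(\theta))-D(x(\theta),x(\theta')). \tag{11}
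$$

*Part (a).* Since $\langle\gamma,x-\bar x\rangle=0$, Lemma A.1 gives
$$
D(x,\bar x)\le2\sum_i\gamma_ix_i\ln\frac{x_i}{\bar x_i}\le4\ln d .
$$

*Part (b).* Combine (7) with the lower bound in (8), and keep only the second term of (2).

*Part (c).* Write $q=x_i(\theta)$. Apply (10) with $g=se_i$, and keep only coordinate $i$ in the lower bound of (8). This gives
$$
\Psi(\theta+se_i)-\Psi(\theta)-sq\le\max_{p\ge0}\{s(p-q)-\gamma_i\mathrm{kl}(p,q)\}=\gamma_iq\Big(e^{s/\gamma_i}-1-\frac s{\gamma_i}\Big).
$$
We have $|s|\le1/(d\bar x_i)\le\gamma_i$, and $e^t-1-t\le t^2$ for $|t|\le1$. So the right side is at most $qs^2/\gamma_i\le d\bar x_iqs^2$.

*Part (d).* Put $\xi^\pm_\omega=\sqrt{x_\omega}\pm\sqrt{x'_\omega}$ and $\eta^\pm_\omega=\sqrt{y_\omega}\pm\sqrt{y'_\omega}$. By Cauchy–Schwarz,
$$
|x^\top A(y-y')|^2\le\sum_\omega c_\omega x_\omega(\eta_\omega^+)^2\cdot\sum_\omega c_\omega x_\omega(\eta_\omega^-)^2 .
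$$
The first sum is at most $4$ by (1). The second is at most $d\,D(y,y')$, by $x\le d\bar x$ and part (b) for player $y$. Similarly,
$$
|(x-x')^\top A(y-y')|^2\le\sum_\omega c_\omega(\xi_\omega^+\eta_\omega^+)^2\cdot\sum_\omega c_\omega(\xi_\omega^-\eta_\omega^-)^2 .
$$
The first sum is at most $16$ by (1). By (7) and (8), $(\xi^-_\omega)^2\le D(x,x')/\gamma_{i(\omega)}\le d\bar x_\omega D(x,x')$. Hence the second sum is at most $d\,D(x,x')D(y,y')$. ∎

### A.2 Proof of Corollary 3.2

For any $x'\in\mathcal X$, the optimality of $x^\mu$ gives $(x^\mu-x')^\top Ay^\mu\le\mu D(x',\bar x)\le4\mu\ln d$. Adding the bound for player $y$ yields $\mathrm{NashConv}(z^\mu)\le8\mu\ln d$. By Theorem 3.1(d), replacing $z^\mu$ with $z$ increases NashConv by at most
$$
2\sqrt{dD(x^\mu,x)}+2\sqrt{dD(y^\mu,y)}\le\sqrt{8dD(z^\mu,z)}.\qquad∎
$$

### A.3 Proof of Lemma A.1

For every information set $I$,
$$
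\sum_{a\in I}n_a\frac{x_a}{\bar x_a}=n_I\frac{x_{p(I)}}{\bar x_{p(I)}}.
$$
Since $n_i=1+\sum_{I:p(I)=i}n_I$, upward induction gives $\sum_{i'\succeq i}x_{i'}/\bar x_{i'}=n_ix_i/\bar x_i$. At the root this reads $\sum_ix_i/\bar x_i=|\Sigma_x|$. Thus $x_i\le d\bar x_i$, and (1) gives the value of $\langle\gamma,x\rangle$.

Whenever numbers satisfy $Q_i=\theta_i+\sum_{I:p(I)=i}V_I$, the constraints defining $\mathcal X$ imply
$$
\langle\theta,x\rangle=Q_\varnothing+\sum_I\sum_{a\in I}x_a(Q_a-V_I). \tag{12}
$$
Apply this to $\gamma_i$, $\Gamma_i$, and $\Gamma_I$. A pure strategy that always picks a maximizer of $\Gamma_a$ shows that the constant value of $\langle\gamma,x\rangle$ is $\Gamma_\varnothing$. Taking $x=\bar x>0$ then forces $\Gamma_a=\Gamma_I$ for all $a\in I$. Upward induction now gives $\sum_{i\succeq a}\gamma_ix_i=\Gamma_Ix_a$ for $a\in I$.

Expand $\ln(x_i/x_i')$ as a sum over the actions in the sequence $i$. Using $\langle\gamma,x-x'\rangle=0$, we obtain
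$$
\sum_i\gamma_i\mathrm{kl}(x_i,x_i')=\sum_I\Gamma_I\sum_{a\in I}x_a\ln\frac{x(a|I)}{x'(a|I)} .
$$
Each inner sum is nonnegative and $\Gamma_I\le\tau_I\le2\Gamma_I$, which proves (8). Finally, the numbers $\Gamma_I$ do not increase down the tree, and $1/d\le\Gamma_I\le\Gamma_\varnothing\le2$. Rounding up to powers of two preserves the monotonicity and the range $[1/d,2]$. ∎

### A.4 Proof of Lemma A.2

By the definition of the response and (12),
$$
D(x,\bar x)-D(x,x(\theta))=\sum_I\sum_{a\in I}x_a(Q_a-V_I)=\langle\theta,x\rangle-\Psi(\theta).
$$
This is (9). Since $D(x,x(\theta))\ge0$, with equality at $x=x(\theta)$, the formula for $\Psi$ as a maximum follows. The function $\Psi$ is smooth by (3), so its subgradient $x(\theta)$ is its gradient.

Subtracting (9) at two score vectors gives
$$
D(x,x(\theta'))-D(x,x(\theta))=\Psi(\theta')-\Psi(\theta)-\langle\theta'-\theta,x\rangle. \tag{13}
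$$
Taking $x=x(\theta)$ gives the first equality in (10). Subtracting this special case from (13) gives (11). For the second equality in (10), substitute (9) into the maximum that defines $\Psi(\theta+g)$. ∎

## Appendix B. Proofs for Theorem 4.1

Throughout, we condition on $\theta^k$. The state of the epoch is the pair of tables. It stays in a compact cube, because every rate is at least $1$ and so every update is a convex combination. The rates are bounded.

For a continuous function $f$ of the state, let $\mathcal Lf$ be the sum, over all entries, of the update rate times the resulting change in $f$. Dynkin's formula gives $\frac{\mathrm d}{\mathrm dt}\mathbb Ef=\mathbb E\mathcal Lf$.

### B.1 Proof of Theorem 4.1

Let $\Delta=D(z^\mu,z^k)$. Define the following functions of the state:
$$
G=D(z^\mu,z),\qquad P=D(z,z^k),\qquad E=E_x+E_y,
$$
$$
E_y=\sum_\omega c_\omega\bar x_\omega\Big(\sqrt{\hat y_\omega}-\sqrt{y^k_\omega}\Big)^2,\qquad E_x=\sum_\omega c_\omega\bar y_\omega\Big(\sqrt{\hat x_\omega}-\sqrt{x^k_\omega}\Big)^2 .
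$$
A subscript $t$ denotes the value at time $t$. Put $\kappa=4d/(\beta^2R)=1/(2(1+S))$.

**Lemma B.1.** *At every state,*
$$
\mathcal LG\le-G+(1-\rho)(\Delta-P)+\kappa(P+E),\qquad \mathcal LE\le P-E .
$$

**Lemma B.2.** *At the start of the epoch, $G_0\le(1-\rho)\Delta+4\rho d\Delta/\mu^2$.*

Consider $U_t=e^t\big(G_t+\kappa(S-t)E_t\big)$ for $0\le t\le S$. By Lemma B.1,
$$
\begin{aligned}
\frac{\mathrm d}{\mathrm dt}\mathbb EU_t&=e^t\,\mathbb E\big[G+\mathcal LG+\kappa(S-t)(E+\mathcal LE)-\kappa E\big]\\
&\le e^t\,\mathbb E\big[(1-\rho)\Delta-\big(1-\rho-\kappa(1+S)\big)P\big]\\
&\le e^t(1-\rho)\Delta .
\end{aligned}
$$
The last step uses $\rho\le1/2$ and $\kappa(1+S)=1/2$.

The tables start at $z^k$, so $E_0=0$ and $U_0=G_0$. Integrating and applying Lemma B.2, we get
$$
\mathbb EG_S\le e^{-S}G_0+(1-e^{-S})(1-\rho)\Delta\le\Big(1-\rho+e^{-S}\frac{4\rho d}{\mu^2}\Big)\Delta=\Big(1-\frac\rho2\Big)\Delta .
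$$
Finally, $z^0=(\bar x,\bar y)$, so $D(z^\mu,z^0)\le8\ln d$ by Theorem 3.1(a). ∎

### B.2 Proof of Lemma B.1

An update of $\hat y_\omega$ changes the score of $i(\omega)$ by
$$
s_\omega=-\frac{c_\omega u_\omega(y_\omega-\hat y_\omega)}{\beta\lambda_\omega}.
$$
Since $\lambda_\omega\ge Rc_\omega\bar x_\omega(y_\omega+\hat y_\omega)$ and $\beta R\ge d$, we have $|s_\omega|\le1/(d\bar x_\omega)$. By (13) and Theorem 3.1(c), the update increases $G$ by at most
$$
s_\omega(x_\omega-x^\mu_\omega)+d\,\bar x_\omega x_\omega s_\omega^2 . \tag{14}
$$
The symmetric bound holds for an update of $\hat x_\omega$.

*Linear terms.* Weighted by their rates, the linear terms for both players sum to $\langle(\hat F-F(z))/\beta,\,z-z^\mu\rangle$. By (5) and $\rho\theta^\mu=-F(z^\mu)/\beta$,
$$
\frac{\hat F-F(z)}\beta=(1-\rho)(\theta^k-\theta)+\rho(\theta^\mu-\theta)-\frac{F(z)-F(z^\mu)}\beta .
$$
The last term is orthogonal to $z-z^\mu$. By (11),
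$$
\langle\theta^k-\theta,z-z^\mu\rangle=\Delta-G-P,\qquad \langle\theta^\mu-\theta,z-z^\mu\rangle\le-G .
$$
So the linear terms contribute at most $-G+(1-\rho)(\Delta-P)$.

*Quadratic terms.* We now use $\lambda_\omega\ge Rc_\omega x_\omega(y_\omega+\hat y_\omega)$:
$$
\begin{aligned}
\sum_\omega\lambda_\omega d\,\bar x_\omega x_\omega s_\omega^2&\le\frac d{\beta^2R}\sum_\omega c_\omega\bar x_\omega\frac{(y_\omega-\hat y_\omega)^2}{y_\omega+\hat y_\omega}\\
&\le\frac{2d}{\beta^2R}\sum_\omega c_\omega\bar x_\omega\big(\sqrt{y_\omega}-\sqrt{\hat y_\omega}\big)^2\\
&\le\kappa\big(D(y,y^k)+E_y\big).
\end{aligned}
$$
The last step inserts $\sqrt{y^k_\omega}$ and applies Theorem 3.1(b) to player $y$. Adding the symmetric bound proves the first inequality of the lemma.

*Tables.* The function $\phi(w)=\big(\sqrt w-\sqrt{y^k_\omega}\big)^2$ is convex. Since $\lambda_\omega\ge1$,
$$
\lambda_\omega\Big[\phi\Big(\hat y_\omega+\frac{y_\omega-\hat y_\omega}{\lambda_\omega}\Big)-\phi(\hat y_\omega)\Big]\le\phi(y_\omega)-\phi(\hat y_\omega).
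$$
Multiply by $c_\omega\bar x_\omega$, sum over the leaves, and apply Theorem 3.1(b). This gives $\mathcal LE_y\le D(y,y^k)-E_y$. The bound for $E_x$ is symmetric. ∎

### B.3 Proof of Lemma B.2

Initially $\hat F=F(z^k)$, so the score vector is $(1-\rho)\theta^k+\rho\theta'$ with $\theta'=-F(z^k)/\mu$. By (9), the map $\theta\mapsto D(z^\mu,z(\theta))$ is convex. Hence
$$
G_0\le(1-\rho)\Delta+\rho D(z^\mu,z(\theta')).
$$
By (10) and Theorem 3.1(d),
$$
\begin{aligned}
D(x^\mu,x(\theta'))&=\max_x\Big\{\frac1\mu(x-x^\mu)^\top A(y^\mu-y^k)-D(x,x^\mu)\Big\}\\
&\le\max_{r\ge0}\Big\{\frac4\mu\sqrt{d\,r\,D(y^\mu,y^k)}-r\Big\}=\frac{4d}{\mu^2}D(y^\mu,y^k).
\end{aligned}
$$
Adding the bound for player $y$ completes the proof. ∎

## Appendix C. Proofs for Theorems 4.2 and 4.3

### C.1 Proof of Theorem 4.2

**Lemma C.1.** *The expected number of updates in an epoch is at most $S\big(2N+16R(1+\ln d)\big)$.*

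**Lemma C.2.** *After $O(N\log N)$ initialization time, each update can be sampled and performed in time $O(\log^4N)$.*

Since $R=O(NS)$, multiplying the two bounds proves the theorem. ∎

### C.2 Proof of Theorem 4.3

The profile $z^k$ and its NashConv can be computed in time $O(N)$, using (3) and backward induction for the best responses.

Our choice of $\mu$ gives $8\mu\ln d=\varepsilon/2$. By Corollary 3.2, the stopping test can fail at $z^k$ only if $D(z^\mu,z^k)>\varepsilon^2/(32d)$. By Theorem 4.1 and Markov's inequality, this has probability at most
$$
\frac{256\,d\ln d}{\varepsilon^2}\Big(1-\frac\rho2\Big)^k .
$$
The expected number of epochs is therefore $O(\rho^{-1}\log(d/\varepsilon))=\tilde O(1+\sqrt{d/N}/\varepsilon)$. By Theorem 4.2, each epoch has expected cost $\tilde O(N)$ conditionally on the past. ∎

### C.3 Proof of Lemma C.1

The table $\hat y$ need not be a strategy, so (1) does not bound the total rate directly. Define $W\in\mathbb R^{\Sigma_x}$ by $W_i=\sum_{\omega:\,i(\omega)=i}c_\omega\hat y_\omega$. By (1), Lemma A.2, and Theorem 3.1(a),
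$$
\sum_\omega\lambda_\omega\le N+R\big(2+\langle W,x+\bar x\rangle\big)\le N+R\big(2+2\Psi(W)+8\ln d\big). \tag{15}
$$
We show that $\mathbb E\Psi(W)\le3$ at all times.

An update of $\hat y_\omega$ changes $W_{i(\omega)}$ by $r_\omega=c_\omega(y_\omega-\hat y_\omega)/\lambda_\omega$. This satisfies
$$
\bar x_\omega|r_\omega|\le\frac1R\le\frac1{2d},\qquad \lambda_\omega|r_\omega|\le c_\omega(y_\omega+\hat y_\omega).
$$
Let $x'=x(W)$ be the response to the scores $W$. Theorem 3.1(c) and (1) give
$$
\begin{aligned}
\mathcal L\Psi(W)&\le\sum_\omega c_\omega x'_\omega(y_\omega-\hat y_\omega)+\frac12\sum_\omega c_\omega x'_\omega(y_\omega+\hat y_\omega)\\
&=\frac32-\frac12\langle W,x'\rangle\le\frac32-\frac12\Psi(W).
\end{aligned}
$$
Initially, $\Psi(W)\le\max_x\sum_\omega c_\omega x_\omega y^k_\omega=1$. Hence $\mathbb E\Psi(W)\le3$ throughout the epoch.

The expectation of (15) is thus at most $N+8R(1+\ln d)$. Adding the rates of the table $\hat x$ and integrating over $[0,S]$ proves the lemma. ∎

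### C.4 Proof of Lemma C.2

**(1) Sampling in a tree.** Consider a fixed rooted binary tree with $O(N)$ nodes and nonnegative masses on its leaves. Suppose that an oracle returns the mass of any rooted subtree. We claim that $O(\log^2N)$ calls suffice to sample a leaf in proportion to its mass.

Every tree of maximum degree three with at least two nodes has an edge whose removal leaves at most $3/4$ of the nodes on each side. Cutting such edges recursively gives a hierarchy of depth $O(\log N)$, which we precompute. Each piece is a rooted subtree with $O(\log N)$ disjoint rooted subtrees removed. Its mass therefore takes $O(\log N)$ calls. We sample by descending the hierarchy.

**(2) Maintaining the response.** Write the recursion (3) as an expression tree of size $O(d)$, splitting long sums into binary ones. Its leaves are the scores $\theta_i$. Its internal nodes are sums or the soft maxima $V_I$.

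Let $f_v(\theta)$ be the value at node $v$. Let $\pi_v$ be the derivative of the root value with respect to $f_v$. By Lemma A.2, $x_i=\pi_v$ when $v$ is the leaf $\theta_i$. By the chain rule,
$$
\sum_{i:\ \theta_i\text{ below }v}x_iW_i=\pi_v\cdot\frac{\mathrm d}{\mathrm dh}f_v(\theta+hW)\Big|_{h=0}. \tag{16}
$$
We maintain access to these quantities in time $O(\log^2d)$ per query and per change of one coordinate of $\theta$ or $W$.

Give the node $V_I$ the temperature $\tau_I$. Give every other node the temperature of its nearest soft-maximum ancestor, or $2$ if it has none. Join each internal node to a child with the largest subtree, provided their temperatures agree. This partitions the expression tree into paths of constant temperature.

A root-to-leaf route leaves such a path only when the subtree size halves or the temperature drops. By Lemma A.1 and the rounding, the temperature drops $O(\log d)$ times. So each route meets $O(\log d)$ paths.

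If $v'$ is the child of $v$ on a path of temperature $\tau$, then
$$
e^{f_v/\tau}=a_v+b_v\,e^{f_{v'}/\tau},
$$
where $a_v$ and $b_v$ depend only on the value of the other child, if there is one. This holds for sums and for soft maxima. The last node of the path contributes a constant map.

For each path, store the compositions of these affine maps in a balanced binary tree. A suffix composition gives $f_v$. If the composition from $v$ up to the top node $v_0$ of its path has slope $b$, then
$$
\frac{\partial f_{v_0}}{\partial f_v}=b\,e^{(f_v-f_{v_0})/\tau}.
$$
The number $\pi_v$ is a product of $O(\log d)$ such factors and of local derivatives on the edges between paths. Changing one score changes one map on each of $O(\log d)$ paths, which we process from bottom to top. Storing every number together with its derivative in $h$ also provides the derivative in (16). Each operation takes time $O(\log^2d)$.

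**(3) Simulating an update.** Expand the rate (6) as
$$
\lambda_\omega=1+Rc_\omega x_\omega y_\omega+Rc_\omega\bar x_\omega y_\omega+Rc_\omega x_\omega\hat y_\omega+Rc_\omega\bar x_\omega\hat y_\omega .
$$
Summed over the leaves, the five terms equal the number of leaves, $R$, $R$, $R\langle W,x\rangle$, and $R\langle W,\bar x\rangle$. The fourth total is given by (16) at the root, and the fifth is maintained directly.

Using these totals and their counterparts for $\hat x$, we draw the waiting time and choose a term. We then sample a leaf in proportion to that term.

- For the first term, choose a uniform leaf.
- For the second and third terms, apply step (1) to the game tree. The mass below a node is its reach probability. This is a chance probability times one sequence-form coordinate of each player, and step (2) supplies these coordinates.
- For the fourth term, sample $i$ in proportion to $x_iW_i$ by applying step (1) to the expression tree, with (16) as the oracle. Then sample $\omega$ with $i(\omega)=i$ in proportion to $c_\omega\hat y_\omega$, using a tree of partial sums.
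- For the fifth term, use trees of partial sums for both choices.

Sampling takes time $O(\log^4N)$. Finally, we query $x_\omega$ and $y_\omega$, apply (6), and update one coordinate each of $\hat F$, $\theta$, and $W$, together with the partial sums. This takes time $O(\log^2N)$. Updates of $\hat x$ are handled symmetrically. ∎
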